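\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[utf8]{inputenc}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\dd}{\mathrm{d}}

\title{Markov chains with non-negative curvature\\ have bounded Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A classical problem of P.-A. Meyer asks when the gradient of a function is controlled in $L^p$ by the square root of the generator. Bakry showed in the 1980s that the curvature condition $\CD(0,\infty)$ is enough for diffusions. For processes with jumps, and for graphs in particular, the known results require extra algebraic or geometric structure. We prove that $\CD(0,\infty)$ alone is enough for every $p\in[2,\infty)$, with a constant depending only on $p$. This range of exponents is optimal. The result extends to negative curvature bounds, and to all symmetric Markov semigroups with a carr\'e du champ. In place of the chain rule, the proof uses the positivity of the bilinear form $\Gamma_2$, tested on the heat flow and its time derivative.
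\end{abstract}

\section{Introduction}
Let $(V,m)$ be a $\sigma$-finite measure space, and let $q$ be a non-negative kernel on $V$ such that $\sup_x q(x,V)<\infty$ and the measure $m(\dd x)q(x,\dd y)$ is symmetric. We call the operator
\begin{eqnarray}
\label{def:Delta}
\Delta f(x) & := & \int_V\left(f(y)-f(x)\right)q(x,\dd y)
\end{eqnarray}
a \emph{jump generator}. The examples to keep in mind are the Laplacian of a graph with bounded degrees, where $m$ is the counting measure, and the generator of a finite reversible Markov chain. We write $P_t:=e^{t\Delta}$ for the heat semigroup, $\|\cdot\|_p$ for the norm of $L^p(m)$, and $\langle f,g\rangle:=\int fg\,\dd m$. On the algebra $\cA:=L^1(m)\cap L^\infty(m)$ of real functions, the carr\'e du champ and its iterate are
\begin{eqnarray*}
\Gamma(f,g) & := & \frac12\left(\Delta(fg)-f\Delta g-g\Delta f\right),\\
\Gamma_2(f,g) & := & \frac12\left(\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(g,\Delta f)\right).
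\end{eqnarray*}
The function $\Gamma(f):=\Gamma(f,f)$ plays the role of the squared gradient. Its value at $x$ is $\frac12\int(f(y)-f(x))^2q(x,\dd y)$. For $\kappa\ge 0$, the Bakry-\'Emery condition $\CD(-\kappa,\infty)$ of \cite{BE,LY} is the requirement that, almost everywhere,
\begin{eqnarray}
\label{def:CD}
\forall f\in\cA,\qquad \Gamma_2(f,f) & \ge & -\kappa\,\Gamma(f).
\end{eqnarray}

Reversibility gives $\|\sqrt{\Gamma(f)}\|_2=\|\sqrt{-\Delta}f\|_2$. Meyer \cite{M76,M84} raised the problem of comparing these two quantities in $L^p$ for general symmetric Markov semigroups; see \cite{JM,JMP} for its history. The upper bound on the gradient is known as the boundedness of the \emph{Riesz transform}. It holds with dimension-free constants for the Euclidean Laplacian \cite{S83} and for the Ornstein-Uhlenbeck operator \cite{M84}. Bakry identified curvature as the common reason.

\begin{theorem}[The case of diffusions, c.f. \cite{B85,B87}]\label{th:bakry}
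Let $\Delta$ be the Laplacian of a complete weighted Riemannian manifold satisfying $\CD(-\kappa,\infty)$, and let $p\in(1,\infty)$. Then $\|\nabla f\|_p\le C_p\|\sqrt{\kappa-\Delta}f\|_p$ for all smooth compactly supported $f$, where $C_p$ depends only on $p$.
\end{theorem}

For $p>2$, the proof goes through an estimate at the conjugate exponent, which relies on the chain rule. Jump generators have no chain rule, which leaves the following question.

\begin{problem}[Meyer's inequality under non-negative curvature]\label{pb:main}
Fix $p\in(2,\infty)$. Is there a constant $C_p<\infty$ such that every jump generator satisfying $\CD(0,\infty)$ also satisfies
\begin{eqnarray}
\label{riesz}
\forall f\in L^p(m),\qquad \big\|\sqrt{\Gamma(f)}\big\|_p & \le & C_p\,\big\|\sqrt{-\Delta}f\big\|_p\ ?
\end{eqnarray}
\end{problem}

The \emph{reverse} inequality for $p\ge 2$ is known to tolerate jumps. Junge and Mei \cite{JM}, building on Bakry's martingale method, derived it from $\Gamma_2\ge0$ under some regularity assumptions, even on von Neumann algebras. By contrast, dimension-free estimates of the form (\ref{riesz}) have been obtained in situations where the gradient commutes with the semigroup in an exact sense. These include convolution semigroups \cite{M76}, the hypercube and products of abelian groups in the work of Lust-Piquard \cite{LP98,LP04}, and semigroups of Fourier or Schur multipliers \cite{JMP,AK}. The case of the hypercube is the main analytic input in Naor's sharp metric $X_p$ inequalities \cite{Naor}.

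A different route is the Calder\'on-Zygmund theory of \cite{ACDH,BR}. It requires volume doubling and Poincar\'e inequalities, which have recently been established for bounded-degree graphs satisfying $\CD(0,\infty)$ \cite{GHH,DLZ}. However, the doubling constant necessarily grows with the degree, so this route does not give a universal constant. To the best of our knowledge, Problem \ref{pb:main} was open even for finite graphs. We solve it in general, and allow negative curvature as well.

\begin{theorem}[Curvature bounds the Riesz transform]\label{th:main}
For each $p\in[2,\infty)$, there is a constant $C_p<\infty$, depending only on $p$, with the following property. If a jump generator satisfies $\CD(-\kappa,\infty)$ for some $\kappa\ge0$, then
\begin{eqnarray}
\label{main}
\forall f\in L^p(m),\qquad \big\|\sqrt{\Gamma(f)}\big\|_p & \le & C_p\,\big\|\sqrt{\kappa-\Delta}f\big\|_p.
\end{eqnarray}
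\end{theorem}

The constant involves neither the degree, nor the smallest jump rate, nor the volume growth. By duality, we also obtain the reverse inequality in the range of exponents complementary to that of \cite{JM}.

\begin{corollary}[The reverse inequality for $p\le 2$]\label{co:dual}
Let $p\in(1,2]$ and $p':=p/(p-1)$. If a jump generator satisfies $\CD(-\kappa,\infty)$ for some $\kappa\ge0$, then
\begin{eqnarray*}
\forall f\in\cA,\qquad \big\|\sqrt{\kappa-\Delta}f\big\|_p & \le & C_{p'}\big\|\sqrt{\Gamma(f)}\big\|_p+\sqrt{\kappa}\,\|f\|_p.
\end{eqnarray*}
\end{corollary}

We use curvature in the spirit of Blachar, Pajot and Salez \cite{BPS}. They read (\ref{def:CD}) as the positivity of a \emph{bilinear} form, and pair $f$ with a second function chosen so that the mixed term can be computed exactly. The Cauchy-Schwarz inequality then improves (\ref{def:CD}) without any chain rule. Their second function is the distance to a vertex of an edge-regular graph, and the improvement is a finite dimension. A general chain has no such distinguished function, but the heat flow always comes with a companion, namely its time derivative. For this pair, the mixed term is exactly the one produced by an integration by parts in time. Completing the square yields a pointwise bound on $\Gamma(f)$ (Lemma \ref{lm:main}), to which Stein's Littlewood-Paley theory \cite{S70} applies.

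Since $C_p$ does not depend on the jump rates, their boundedness is only a convenience. We remove it in Section \ref{sec:general}, where Theorem \ref{th:main} is extended to all symmetric Markov semigroups with a carr\'e du champ. The other restrictions are needed: Section \ref{sec:counter} shows that (\ref{main}) fails for $p<2$, and that the shift by $\kappa$ cannot be dropped. We do not determine the optimal growth of $C_p$, which is at most linear for diffusions \cite{CaD}, and we do not treat the non-commutative setting of \cite{JM}.

\section{Proof of the main result}
The operator $\Delta$ is bounded on the Banach algebra $\cA$ and on each $L^p(m)$, and $P_t$ is a contraction on these spaces. The square root is given by
\begin{eqnarray}
\label{sqrt}
\sqrt{\kappa-\Delta}f & = & \frac{1}{2\sqrt\pi}\int_0^\infty\left(f-e^{-\kappa t}P_tf\right)\frac{\dd t}{t^{3/2}},
\end{eqnarray}
which implies that
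\begin{eqnarray}
\label{shift}
\big\|\sqrt{\kappa-\Delta}f-\sqrt{-\Delta}f\big\|_p & \le & \sqrt\kappa\,\|f\|_p.
\end{eqnarray}
As $\CD(0,\infty)$ implies $\CD(-\kappa,\infty)$ for all $\kappa>0$, it is enough to prove Theorem \ref{th:main} and Corollary \ref{co:dual} for $\kappa>0$. Both sides of (\ref{main}) are continuous semi-norms on $L^p(m)$ when $p\ge2$, so we may take $f\in\cA$. Finally, the case $p=2$ is immediate.

We therefore fix $\kappa>0$ and $p\in(2,\infty)$, assume $\CD(-\kappa,\infty)$, and set
\begin{eqnarray*}
A\ :=\ \kappa-\Delta,\qquad T_t\ :=\ e^{-tA}\ =\ e^{-\kappa t}P_t,\qquad \cQ\ :=\ \Gamma_2+\kappa\,\Gamma.
\end{eqnarray*}
Our assumption says that the symmetric bilinear map $\cQ$ is positive semi-definite. We also fix $f\in\cA$, and consider its damped heat flow together with the time derivative:
\begin{eqnarray*}
u_t\ :=\ T_tf, & & v_t\ :=\ \partial_tu_t\ =\ -AT_tf.
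\end{eqnarray*}
Both decay like $e^{-\kappa t}$ in $\cA$, which justifies the integrations below. All the $\cA$-valued curves that we use are entire in $t$, and we choose versions that are continuous in $t$ at every point of $V$. An inequality that holds almost everywhere for each $t$ then holds almost everywhere for all $t$ at once. The following lemma is the new ingredient.

\begin{lemma}[Pairing the heat flow with its derivative]\label{lm:main}
Almost everywhere,
\begin{eqnarray}
\label{key}
\Gamma(f) & \le & 8\int_0^\infty t\,\Delta P_t\Gamma(u_t,v_t)\,\dd t+8\int_0^\infty t\,(P_t+t\Delta P_t)\Gamma(v_t)\,\dd t.
\end{eqnarray}
\end{lemma}
\begin{proof}
Write $a_t:=\Gamma(u_t)$, $b_t:=\Gamma(u_t,v_t)$ and $c_t:=\Gamma(v_t)$. Both $u$ and $v$ solve the equation $\partial_tw=\Delta w-\kappa w$, so the definition of $\Gamma_2$ gives
\begin{eqnarray*}
\Delta a_t-\partial_ta_t & = & 2\cQ(u_t,u_t),\\
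\Delta b_t-\partial_tb_t & = & 2\cQ(u_t,v_t),\\
\Delta c_t-\partial_tc_t & = & 2\cQ(v_t,v_t).
\end{eqnarray*}
Moreover, $\partial_ta_t=2b_t$. For any smooth curve $y$, we have $\partial_t(P_ty_t)=P_t(\Delta y_t+\partial_ty_t)$. We use the identities above to eliminate $\Delta y_t$ when $y=a$, and to eliminate $\partial_ty_t$ when $y=b$ or $y=c$:
\begin{eqnarray*}
\partial_t(P_ta_t) & = & P_t\left(4b_t+2\cQ(u_t,u_t)\right),\\
\partial_t(P_tb_t) & = & P_t\left(2\Delta b_t-2\cQ(u_t,v_t)\right),\\
\partial_t(P_tc_t) & = & P_t\left(2\Delta c_t-2\cQ(v_t,v_t)\right).
\end{eqnarray*}
Now consider $\Lambda_t:=P_t\left(a_t-4tb_t-4t^2c_t\right)$. In its derivative, the terms $\pm4P_tb_t$ cancel, and the terms involving $\cQ$ form a perfect square:
\begin{eqnarray*}
\partial_t\Lambda_t & = & P_t\left(2\cQ(u_t,u_t)+8t\,\cQ(u_t,v_t)+8t^2\cQ(v_t,v_t)\right)-8P_t\left(t\Delta b_t+tc_t+t^2\Delta c_t\right)\\
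& = & 2P_t\cQ(u_t+2tv_t,u_t+2tv_t)-8P_t\left(t\Delta b_t+tc_t+t^2\Delta c_t\right)\\
& \ge & -8P_t\left(t\Delta b_t+tc_t+t^2\Delta c_t\right).
\end{eqnarray*}
Since $\Lambda_0=\Gamma(f)$ and $\Lambda_t\to0$ in $\cA$ as $t\to\infty$, integrating over $(0,\infty)$ gives (\ref{key}).
\end{proof}

The point of (\ref{key}) is that $u_t$ appears only once, and behind the operator $t\Delta P_t$, which satisfies a square function estimate. To exploit this, we need two classical facts. The first is a pair of gradient estimates (see \cite{BGL} for diffusions and \cite{KKRT} for graphs), whose proof we recall.

\begin{lemma}[Gradient estimates]\label{lm:grad}
For all $g\in\cA$ and $t\ge0$,
\begin{eqnarray*}
\Gamma(T_tg)\ \le\ P_t\Gamma(g), & \textrm{ and } & 2t\,\Gamma(T_tg)\ \le\ P_t(g^2).
\end{eqnarray*}
\end{lemma}
\begin{proof}
For $s\in[0,t]$, put $g_s:=T_{t-s}g$. Then $\partial_sP_s\Gamma(g_s)=2P_s\cQ(g_s,g_s)\ge0$, so that $\Gamma(T_tg)\le P_s\Gamma(g_s)\le P_t\Gamma(g)$. This contains the first claim. It also shows that
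\begin{eqnarray*}
\partial_sP_s(g_s^2) & = & 2P_s\left(\Gamma(g_s)+\kappa g_s^2\right)\ \ge\ 2\Gamma(T_tg),
\end{eqnarray*}
and the second claim follows upon integrating over $[0,t]$.
\end{proof}

The second fact concerns the maximal function and the square function
\begin{eqnarray*}
Mg\ :=\ \sup_{t>0}\left(|P_tg|+t|\Delta P_tg|\right), & & Gg\ :=\ \left(\int_0^\infty t\,(\Delta P_tg)^2\,\dd t\right)^{1/2}.
\end{eqnarray*}
Stein \cite[Chapters III and IV]{S70} proved that for each $r\in(1,\infty)$, there is a constant $K_r<\infty$, depending only on $r$, such that
\begin{eqnarray}
\label{stein}
\forall g\in L^r(m),\qquad \|Mg\|_r+\|Gg\|_r & \le & K_r\|g\|_r.
\end{eqnarray}
This holds for every strongly continuous semigroup of self-adjoint operators on $L^2(m)$ that preserve positivity, contract all $L^p$ norms and fix the constants. It requires neither curvature nor continuity of paths.

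As in Meyer's approach \cite{M76}, we compare both sides of (\ref{main}) with an intermediate square function, here
\begin{eqnarray*}
S & := & \left(\int_0^\infty t\,\Gamma(v_t)\,\dd t\right)^{1/2}.
\end{eqnarray*}
From now on, $r:=p/(p-2)\in(1,\infty)$ is the exponent conjugate to $p/2$. The next lemma is the step for which an exact commutation between the gradient and the semigroup is traditionally used. We deduce it from Lemma \ref{lm:main} instead, treating the first integral in (\ref{key}) like a paraproduct, with one maximal function and two square functions.

\begin{lemma}[The square function controls the gradient]\label{lm:lower}
We have
\begin{eqnarray*}
\big\|\sqrt{\Gamma(f)}\big\|_p & \le & \left(8K_r\sqrt{K_{p/2}}+\sqrt{8K_r}\right)\|S\|_p.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Set $N:=\|\sqrt{\Gamma(f)}\|_p$, which is finite because $\Gamma(f)\in\cA$. Let $g\in\cA$ be non-negative with $\|g\|_r\le1$. Integrating (\ref{key}) against $g$, and using the symmetry of $P_t$ and $\Delta$, we get
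\begin{eqnarray*}
\langle g,\Gamma(f)\rangle & \le & 8\int_0^\infty t\,\langle\Delta P_tg,\Gamma(u_t,v_t)\rangle\,\dd t+8\int_0^\infty t\,\langle P_tg+t\Delta P_tg,\Gamma(v_t)\rangle\,\dd t.
\end{eqnarray*}
The second integral is at most $\langle Mg,S^2\rangle$. For the first one, Lemma \ref{lm:grad} gives $\Gamma(u_t)\le M\Gamma(f)$ for all $t$. Applying the Cauchy-Schwarz inequality to $\Gamma$ and then to the time integral, we find
\begin{eqnarray*}
\int_0^\infty t\,|\Delta P_tg|\,|\Gamma(u_t,v_t)|\,\dd t & \le & \sqrt{M\Gamma(f)}\int_0^\infty t\,|\Delta P_tg|\sqrt{\Gamma(v_t)}\,\dd t\ \le\ \sqrt{M\Gamma(f)}\cdot Gg\cdot S.
\end{eqnarray*}
Since $\frac1r+\frac1p+\frac1p=1$, H\"older's inequality and (\ref{stein}) yield
\begin{eqnarray*}
\langle g,\Gamma(f)\rangle & \le & 8\,\|Gg\|_r\,\|M\Gamma(f)\|_{p/2}^{1/2}\,\|S\|_p+8\,\|Mg\|_r\,\|S\|_p^2\\
& \le & 8K_r\sqrt{K_{p/2}}\,N\,\|S\|_p+8K_r\|S\|_p^2.
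\end{eqnarray*}
The supremum of the left-hand side over $g$ is $\|\Gamma(f)\|_{p/2}=N^2$. The claim follows, because $N^2\le\alpha N+\beta$ implies $N\le\alpha+\sqrt\beta$ for any $\alpha,\beta\ge0$.
\end{proof}

It remains to bound $S$. That gradient estimates control such square functions for $p\ge2$ is a known principle, see for instance \cite{M76,CoD}. Here is a short proof in our setting.

\begin{lemma}[The square root controls the square function]\label{lm:upper}
We have
\begin{eqnarray*}
\|S\|_p & \le & \sqrt{2\pi K_r}\,K_p\,\big\|\sqrt{A}f\big\|_p.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Set $W:=(\int_0^\infty v_t^2\,\dd t)^{1/2}$. Since $v_{2t}=T_tv_t$, the second estimate in Lemma \ref{lm:grad} gives
\begin{eqnarray*}
S^2 & = & \int_0^\infty4t\,\Gamma(T_tv_t)\,\dd t\ \le\ 2\int_0^\infty P_t(v_t^2)\,\dd t.
\end{eqnarray*}
Thus $\langle g,S^2\rangle\le2\langle Mg,W^2\rangle$ for every non-negative $g\in\cA$. By duality and (\ref{stein}),
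\begin{eqnarray}
\label{SW}
\|S\|_p^2 & \le & 2K_r\|W\|_p^2.
\end{eqnarray}
Now put $h:=\sqrt Af$, and recall that
\begin{eqnarray}
\label{invsqrt}
A^{-1/2} & = & \frac1{\sqrt\pi}\int_0^\infty T_s\,\frac{\dd s}{\sqrt s}.
\end{eqnarray}
Writing $v_t=-A^{-1/2}AT_th$ and substituting $s=\sigma t$, we obtain
\begin{eqnarray*}
v_t & = & -\frac1{\sqrt\pi}\int_0^\infty\sqrt t\,AT_{(1+\sigma)t}h\,\frac{\dd\sigma}{\sqrt\sigma}.
\end{eqnarray*}
Minkowski's inequality in $L^2(\dd t)$ then gives
\begin{eqnarray*}
W & \le & \frac1{\sqrt\pi}\int_0^\infty\frac{\dd\sigma}{(1+\sigma)\sqrt\sigma}\left(\int_0^\infty t\,(AT_th)^2\,\dd t\right)^{1/2}\ =\ \sqrt\pi\left(\int_0^\infty t\,(AT_th)^2\,\dd t\right)^{1/2}.
\end{eqnarray*}
Finally, $|AT_th|\le|\Delta P_th|+\kappa e^{-\kappa t}Mh$ and $\int_0^\infty t\kappa^2e^{-2\kappa t}\dd t=\frac14$, so $W\le\sqrt\pi\,(Gh+\frac12Mh)$. By (\ref{stein}), $\|W\|_p\le\sqrt\pi K_p\|h\|_p$, and we conclude by (\ref{SW}).
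\end{proof}

Theorem \ref{th:main} follows from Lemmas \ref{lm:lower} and \ref{lm:upper}, whose constants depend only on $p$.

\begin{proof}[Proof of Corollary \ref{co:dual}]
Here $p\in(1,2]$, and still $\kappa>0$. Let $g\in\cA$ with $\|g\|_{p'}\le1$, and set $\varphi:=A^{-1/2}g\in\cA$. Then $\|\varphi\|_{p'}\le\kappa^{-1/2}$ by (\ref{invsqrt}), and $\|\sqrt{\Gamma(\varphi)}\|_{p'}\le C_{p'}$ by Theorem \ref{th:main}. Hence
\begin{eqnarray*}
\langle\sqrt Af,g\rangle\ =\ \langle Af,\varphi\rangle & = & \int_V\Gamma(f,\varphi)\,\dd m+\kappa\langle f,\varphi\rangle\ \le\ C_{p'}\big\|\sqrt{\Gamma(f)}\big\|_p+\sqrt\kappa\,\|f\|_p.
\end{eqnarray*}
Taking the supremum over $g$ concludes the proof.
\end{proof}

\section{Extension to unbounded generators}
\label{sec:general}
In this section, $(P_t)_{t\ge0}$ is any semigroup of $m$-reversible Markov kernels on $V$ that is strongly continuous on $L^2(m)$, hence on $L^p(m)$ for all $p\in[1,\infty)$. Let $\Delta$ be its generator, and let $\cD$ be the domain of $\sqrt{-\Delta}$ in $L^2(m)$, with the graph norm. We assume that there is a carr\'e du champ, that is, a continuous, symmetric, positive semi-definite bilinear map $\Gamma\colon\cD\times\cD\to L^1(m)$ such that
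\begin{eqnarray}
\label{variance}
P_t(f^2)-(P_tf)^2 & = & 2\int_0^tP_s\Gamma(P_{t-s}f)\,\dd s
\end{eqnarray}
for all $f\in\cD$ and $t\ge0$. In this generality, the condition $\CD(-\kappa,\infty)$ is understood in its usual integrated form:
\begin{eqnarray}
\label{def:BE}
\forall f\in\cD,\quad\forall t\ge0,\qquad\Gamma(P_tf) & \le & e^{2\kappa t}P_t\Gamma(f).
\end{eqnarray}

\begin{theorem}[General symmetric Markov semigroups]\label{th:general}
Suppose that (\ref{def:BE}) holds for some $\kappa\ge0$, and let $p\in[2,\infty)$. If $f\in\cD\cap L^p(m)$ and $\sqrt{-\Delta}f\in L^p(m)$, then
\begin{eqnarray}
\label{general}
\big\|\sqrt{\Gamma(f)}\big\|_p & \le & C_p\left(\big\|\sqrt{-\Delta}f\big\|_p+\sqrt\kappa\,\|f\|_p\right),
\end{eqnarray}
where $C_p$ is the constant of Theorem \ref{th:main}.
\end{theorem}
\begin{proof}
For $\varepsilon>0$, the operator $\Delta_\varepsilon:=(P_\varepsilon-\mathrm{Id})/\varepsilon$ is a jump generator. We first bound its curvature. By (\ref{variance}), its carr\'e du champ is given on $\cD$ by
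\begin{eqnarray}
\label{Geps}
\Gamma^\varepsilon(g) & = & \frac1\varepsilon\int_0^\varepsilon P_s\Gamma(P_{\varepsilon-s}g)\,\dd s+\frac{(P_\varepsilon g-g)^2}{2\varepsilon}.
\end{eqnarray}
Using (\ref{def:BE}) for the first term and Jensen's inequality for the second, we get $\Gamma^\varepsilon(P_tg)\le e^{2\kappa t}P_t\Gamma^\varepsilon(g)$. This extends to all $g\in L^2(m)$ by density. Now $e^{t\Delta_\varepsilon}=\sum_{n\ge0}w_nP_{n\varepsilon}$, where $(w_n)$ is the Poisson law with mean $t/\varepsilon$. By the triangle inequality for $\sqrt{\Gamma^\varepsilon}$ and the Cauchy-Schwarz inequality,
\begin{eqnarray*}
\Gamma^\varepsilon(e^{t\Delta_\varepsilon}g) & \le & \Big(\sum_{n\ge0}w_ne^{\kappa n\varepsilon}\sqrt{P_{n\varepsilon}\Gamma^\varepsilon(g)}\Big)^2\ \le\ e^{2\kappa_\varepsilon t}\,e^{t\Delta_\varepsilon}\Gamma^\varepsilon(g),
\end{eqnarray*}
where $\kappa_\varepsilon:=(e^{2\kappa\varepsilon}-1)/(2\varepsilon)$. Differentiating at $t=0$ shows that $\Delta_\varepsilon$ satisfies $\CD(-\kappa_\varepsilon,\infty)$. Theorem \ref{th:main} and (\ref{shift}) therefore give
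\begin{eqnarray}
\label{approx}
\big\|\sqrt{\Gamma^\varepsilon(f)}\big\|_p & \le & C_p\left(\big\|\sqrt{-\Delta_\varepsilon}f\big\|_p+\sqrt{\kappa_\varepsilon}\,\|f\|_p\right).
\end{eqnarray}

We now let $\varepsilon\to0$, so that $\kappa_\varepsilon\to\kappa$. Suppose first that $f$ lies in the domain of $\Delta$ in both $L^2(m)$ and $L^p(m)$. The Poisson representation shows that $e^{t\Delta_\varepsilon}f\to P_tf$ in $L^p(m)$, and that
\begin{eqnarray*}
\|f-e^{t\Delta_\varepsilon}f\|_p & \le & \min\left(2\|f\|_p,\,t\|\Delta f\|_p\right).
\end{eqnarray*}
Formula (\ref{sqrt}) remains valid on the domain of $\Delta$, so dominated convergence gives $\sqrt{-\Delta_\varepsilon}f\to\sqrt{-\Delta}f$ in $L^p(m)$. On the other hand, for $g=f$, the first term in (\ref{Geps}) tends to $\Gamma(f)$ in $L^1(m)$, hence almost everywhere along a subsequence, while the second term is non-negative. Fatou's lemma turns (\ref{approx}) into (\ref{general}).

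For a general $f$, we apply this to $f_\delta:=\frac1\delta\int_0^\delta P_sf\,\dd s$, which lies in both domains. Replacing $f$ by $f_\delta$ does not increase the right-hand side of (\ref{general}). As $\delta\to0$, we have $f_\delta\to f$ in $\cD$, so $\Gamma(f_\delta)\to\Gamma(f)$ in $L^1(m)$. A second use of Fatou's lemma completes the proof.
\end{proof}

\section{Two counter-examples}
\label{sec:counter}
We end by checking that the hypotheses of Theorem \ref{th:main} are needed. Both phenomena are known. In particular, the failure of (\ref{riesz}) for $p<2$ was observed on the hypercube by Lamberton (see \cite{LP98}). The examples below only use two or three states.

\begin{lemma}[The range $p\ge2$ is optimal]
If $p\in(1,2)$, then no constant $C_p$ makes (\ref{riesz}) true for all two-state chains satisfying $\CD(0,\infty)$.
\end{lemma}
\begin{proof}
Take $V=\{0,1\}$ with $m(1)=\varepsilon$ and $m(0)=1-\varepsilon$, and let $\Delta f:=\int f\,\dd m-f$. Then $\Gamma(f,\Delta f)=-\Gamma(f)$, so that
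\begin{eqnarray*}
2\Gamma_2(f,f) & = & \int_V\Gamma(f)\,\dd m+\Gamma(f)\ \ge\ 0.
\end{eqnarray*}
For $f(x):=x$, we have $\sqrt{-\Delta}f=f-\varepsilon$ and $\Gamma(f)(0)=\varepsilon/2$. Therefore,
\begin{eqnarray*}
\big\|\sqrt{-\Delta}f\big\|_p\ \le\ (2\varepsilon)^{1/p}, & \textrm{ while } & \big\|\sqrt{\Gamma(f)}\big\|_p\ \ge\ (1-\varepsilon)^{1/p}\sqrt{\varepsilon/2}.
\end{eqnarray*}
Since $p<2$, this contradicts (\ref{riesz}) as $\varepsilon\to0$.
\end{proof}

\begin{lemma}[The shift by $\kappa$ is necessary]
If $p\in(2,\infty)$, then no constant $C_p$ makes (\ref{riesz}) true for all three-state chains satisfying $\CD(-2,\infty)$.
\end{lemma}
\begin{proof}
Take $V=\{-1,0,1\}$ with $m(\pm1)=1$ and $m(0)=\varepsilon\le1$. The only non-zero rates are $q(0,\pm1)=1$ and $q(\pm1,0)=\varepsilon$. Expanding the definition of $\Gamma_2$ as in \cite{LY}, we find
\begin{eqnarray*}
4\Gamma_2(f,f)(x) & = & \sum_{y,z}q(x,y)q(y,z)\left(f(x)-2f(y)+f(z)\right)^2+2\left(\Delta f(x)\right)^2\\
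& & -\sum_yq(x,y)\left(q(x,V)+q(y,V)\right)\left(f(y)-f(x)\right)^2.
\end{eqnarray*}
All total rates are at most $2$, so $\CD(-2,\infty)$ holds. The function $f(x):=x$ satisfies $\Delta f=-\varepsilon f$ and $\Gamma(f)(0)=1$. Therefore,
\begin{eqnarray*}
\big\|\sqrt{-\Delta}f\big\|_p\ =\ 2^{1/p}\sqrt\varepsilon, & \textrm{ while } & \big\|\sqrt{\Gamma(f)}\big\|_p\ \ge\ \varepsilon^{1/p}.
\end{eqnarray*}
Since $p>2$, this contradicts (\ref{riesz}) as $\varepsilon\to0$.
\end{proof}

\end{document}
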